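\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\title{Definable groups in supersimple theories\\ and a trichotomy for $D$-rank 1 types}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}

\def\proof{\noindent\textbf{Proof:} }
\def\qed{\hfill$\Box$\par\medskip}
\def\CC{{\cal C}}
\newcommand{\ind}{\mathbin{\smile\hskip-0.64em\raisebox{0.4ex}{$|$}\hskip0.36em}}
\newcommand{\germ}[2]{\langle #1,#2\rangle}

\begin{document}
\maketitle

\begin{abstract}
We prove that in a supersimple theory the connected component of a hyperdefinable group of ordinal $SU$-rank is an inverse limit of type-definable groups, and is isogenous to a definable group. We then show that every group configuration in a supersimple theory comes from a definable group action, with no assumption of higher amalgamation. It follows that in any simple theory a non-trivial 1-based type of $D$-rank 1 is, up to parameters and interalgebraicity, a generic type of a definable abelian group. This turns Shami's dichotomy for $D$-rank 1 types into a trichotomy.
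\end{abstract}

\section{Introduction}
Two theorems describe the minimal types of $D$-rank 1 in a stable theory. By Buechler [B], such a type has Morley rank 1 unless it is 1-based. By Hrushovski [H], if it is 1-based and non-trivial then it comes from a definable abelian group. Shami [S] extended the first theorem to simple theories. Here we extend the second.

The stable proof rests on the group configuration theorem, and the difficulty in simple theories is to make the resulting group definable. Ben-Yaacov, Toma\v{s}i\'c and Wagner [BY, BTW, TW] obtained an almost hyperdefinable group, that is, a quotient by an equivalence relation that is not known to be type-definable. Their group is definable when the theory is $\omega$-categorical. Assuming 4-amalgamation, de Piro, Kim and Millar [DKM] obtained a hyperdefinable group, and Kim [K] a hyperdefinable action. We prove that \emph{in every supersimple theory the group and the action can be taken definable} (Theorem \ref{config}).

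The main step is a structure theorem: \emph{in a supersimple theory, the connected component of a hyperdefinable group of ordinal $SU$-rank is an inverse limit of type-definable groups, and is isogenous to a definable group} (Theorem \ref{main}). Wagner [W, W1] showed that a type-definable group in such a theory is an intersection of definable groups. Elimination of hyperimaginaries [BPW] does not formally reduce our theorem to his, since it treats one complete type at a time and a group is not a complete type. What it leaves open is that the group has a central Lie subgroup made of bounded elements. A copy of $\mathbb R$ of this kind would not be hyperdefinable, so it could not even be factored out. Section 3 shows that such subgroups do not occur.

Section 4 produces a group to which the structure theorem can be applied. The multi-valued product of germs, its core relation and the rigidification by parameters used there are adapted from [BY, BTW]. The counting argument at its end is modelled on R\aa dstr\"om's cancellation law for convex sets [R]. Section 5 proves the group configuration theorem, and Section 6 contains the applications to 1-based types.

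Throughout, $T$ is a complete simple theory and $\CC$ is a large saturated model of $T$. \emph{Definable} means definable in $\CC^{eq}$ with parameters.

\section{Preliminaries}
We use forking, canonical bases and hyperimaginaries as presented in [W] and [C]. Elements are hyperimaginaries unless we say otherwise. A set is \emph{closed} if it is boundedly closed, and we identify a closed set with a hyperimaginary enumerating it. To \emph{work over} a set means to add its bounded closure to all parameter sets without writing it.

\subsection{Independence}

\begin{fact}\label{it}
1) (The independence theorem.) Let $C$ be closed, $A\ind_C B$, $a\equiv_C b$, $a\ind_C A$ and $b\ind_C B$. Then there is $c\ind_C AB$ with $c\equiv_{CA}a$ and $c\equiv_{CB}b$.

\noindent 2) If $p\in S(A)$, the condition ``$x\models p$ and $x\ind_A y$'' is type-definable over $A$. The condition $x\equiv_{bdd(z)}y$ is type-definable in $x,y,z$.
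\end{fact}

\begin{remark}\label{cb}\em
Let $B$ be closed, $x\ind B$, $y\in bdd(xB)$ and $e=Cb(xy/B)$. Then $y\in bdd(xe)$. If $C\subseteq B$ is closed and $y\in bdd(xC)$, then $xy\ind_C B$, so $e=Cb(xy/C)\subseteq C$.
\end{remark}

\begin{fact}\label{ss}
Let $T$ be supersimple.

\noindent 1) {\rm [BPW]} Every hyperimaginary is interdefinable with a sequence of imaginaries. If it has ordinal $SU$-rank, it is therefore bounded over finitely many of them.

\noindent 2) {\rm [W, Section 5.2]} A type $p\in S(A)$ of an imaginary has finite weight. That is, there is $n<\omega$ such that whenever $C\supseteq A$, $x\models p$, $x\ind_A C$ and $y_0,\dots,y_n$ are independent over $C$, we have $x\ind_C y_i$ for some $i$.
\end{fact}

\subsection{Groups}
We use the basic theory of generic elements of hyperdefinable groups [W, Chapter 4], [W1]. In particular, if $g$ is generic over $Bh$ then so are $g^{-1}$, $gh$ and $hg$. An element generic over $B$ is independent from $B$ over the parameters of the group. $G^0_M$ denotes the smallest $M$-hyperdefinable subgroup of $G$ of bounded index.

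\begin{fact}\label{subgroup}{\rm [W, Section 4.4]}
Work over a set over which $G$ is hyperdefinable. Let $Z\subseteq G$ be non-empty and type-definable, with $k^{-1}k'\in Z$ for all independent $k,k'\in Z$. Then $Z\cdot Z$ is a subgroup, and all its generic elements lie in $Z$.
\end{fact}

\begin{remark}\label{stab}\em
Let $p$ be a generic type of $G$ over a model $M$. By the independence theorem, Fact \ref{subgroup} applies to $\{k\mid \exists a\models p\ (a\ind_M k,\ ak\models p)\}$, and the resulting subgroup is $G^0_M$. So every generic element of $G^0_M$ equals $a^{-1}b$ for some independent $a,b\models p$.
\end{remark}

\begin{fact}\label{chunk}{\rm [W, Theorem 4.7.1]}
Let $P$ be a hyperdefinable set with a type-definable product $ab\in P$, defined for independent $a,b\in P$. Assume that $ab$ is independent from $a$ and from $b$, and that $(ab)c=a(bc)$ for independent $a,b,c$. Assume also that for independent $a,b$ there are $c,c'$, each independent from $a$ and from $b$, with $ac=b=c'a$. Then there is a hyperdefinable group $G$ and a product-preserving hyperdefinable bijection from $P$ onto the set of generic elements of $G$, all over the same parameters.
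\end{fact}

\begin{fact}\label{wagner}{\rm [W, Theorem 5.5.4]}
If $T$ is supersimple, a type-definable group $H$ in $\CC^{eq}$ is an intersection of definable subgroups of a definable group.
\end{fact}

\noindent Note that $H$ has bounded index in a finite intersection of these subgroups of least $D$-rank.

\section{Hyperdefinable groups of ordinal rank}
In this section $T$ is supersimple.

\begin{theorem}\label{main}
Let $G$ be a group hyperdefinable over a model $M$, with $SU(G)<\infty$. Then $G^0_M$ has a non-empty family of bounded $M$-hyperdefinable central subgroups $K$, with trivial intersection, such that each $G^0_M/K$ is $M$-hyperdefinably isomorphic to a type-definable group in $\CC^{eq}$. In particular, each $G^0_M/K$ is isomorphic to a subgroup of bounded index of a definable group.
\end{theorem}

The family may be closed under finite intersections, and then $G^0_M$ is the inverse limit of the quotients, by compactness.

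We work over $M$, so bounded elements lie in $dcl(\emptyset)$, and we assume $G=G^0_M$. A subset of $G$, or of a power of $G$, is \emph{open} if its complement is type-definable. This is the topology of the compact Hausdorff space $S_G$ of types of elements of $G$.

\begin{lemma}\label{lca}
The group $N$ of bounded central elements of $G$ is open. With the topology induced from $S_G$, it is a locally compact abelian group.
\end{lemma}

\proof Let $p$ be a generic type. By Fact \ref{ss} there is a type-definable map $x\mapsto x_0$ from $p^\CC$ to an imaginary sort with $x\in bdd(x_0)$. The complement $O$ of $\{x^{-1}y\mid x,y\models p,\ x_0\neq y_0\}$ is open and contains 1. By compactness there is an open $V\ni 1$ with $V^{-1}V\subseteq O$.

Let $g\in V$, and let $g'\equiv g$ be independent from $g$. If $x\models p$ and $x\ind g$, then $xg^{-1}$ is generic over $g$. So the independence theorem gives $h$, generic over $gg'$, with $hg\models p$ and $hg'\models p$. As $(hg)^{-1}hg'\in O$, we have $(hg)_0=(hg')_0$, and hence $g^{-1}g'\in bdd(hg)$. Since $hg\ind gg'$, the element $g^{-1}g'$ is bounded. Thus $g'\in bdd(g)$, and $g$ is bounded.

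The set of $g$ whose conjugacy class lies in $V$ is open and contains 1. Each such $g$ is bounded and has a centralizer of bounded index, so it is central. Translations by elements of $N$ are homeomorphisms of $S_G$, so $N$ is open, and therefore locally compact. Finally, the closed map $S_{G\times G}\to S_G\times S_G$ is bijective over $N\times N$, so the group operations are continuous on $N$.\qed

A locally compact abelian group has arbitrarily small compact subgroups $K$ such that the quotient has an open subgroup that is a connected Lie group [HR, Theorem 9.6]. Compact subsets of $N$ are type-definable. We fix such a $K\leq N$ and replace $G$ by $G/K$. Now $G$ has an open central subgroup $\Lambda$, consisting of bounded elements, which is a connected abelian Lie group. We shall prove that $\Lambda$ is trivial.

Write $g\simeq h$ if $g\Lambda=h\Lambda$. This is an open congruence relation, and equivalent elements are interdefinable. Fix an open, relatively compact $\Omega\subseteq\Lambda$ with $1\in\Omega$ such that $\Omega\Omega^{-1}$ contains no non-trivial subgroup.

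Let $(g_i)$ be a Morley sequence in a generic type, let $p=tp(g_0^{-1}g_1)$ and put $X=p^\CC$. Then $p$ is generic, and there are independent $x,a\in X$ with $xa\in X$. Fix $r=tp(x,a,xa)$ for such a pair.

By Fact \ref{ss} and compactness there is a type-definable map $x\mapsto x_0$ from $X$ to an imaginary sort such that $x_0=y_0$ implies $x^{-1}y\in\Omega$. The set $\{t\in\Lambda\mid xt\in X,\ (xt)_0=x_0\}$ does not depend on $x\in X$. So it is a subgroup contained in $\Omega$, and hence trivial. Thus the map is injective, and we may regard $p$ as a type in an imaginary sort.

By compactness, the $\simeq$-class of an element of $G$ is determined by finitely many coordinates of a real sequence representing it. Let $Z$ be the disjoint union, in one imaginary sort, of $X$ and the set of these finite tuples. We get a type-definable relation ``$z$ \emph{names} $g$'' between $Z$ and $G$. Every $g\in G$ has a name, every $z\in Z$ names something, elements with a common name are $\simeq$-equivalent, and each element of $X$ names itself.

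We will have to quantify over definable supersets of $Z$, whose elements need not name anything. The next lemma assigns group elements to them, relative to a base point.

\begin{lemma}\label{chain}
There are a definable set $Y\supseteq Z$ and a type-definable relation $\Delta\subseteq Y\times Y\times G$, both over $M$, such that:

\noindent 1) for every $y\in Y$ there are $o\equiv y$ and $h\in G$ with $o\ind y$ and $\Delta(o,y,h)$;

\noindent 2) if $y,y'$ name $g,g'$ and $\Delta(y,y',h)$ holds, then $gh\simeq g'$.
\end{lemma}

\proof Let $\mu(y,z,x)$ be the partial type saying that $y,z,x$ name $g,k,gk$ for some $g,k$. Call a formula $\beta(x,x')$ \emph{tight} if any $x,x'\in Z$ satisfying it name $\simeq$-equivalent elements. Since $\simeq$ is open, every type-definable set of pairs naming equivalent elements is contained in the set defined by a tight formula.

Assume the lemma is false. We construct tight formulas $\beta_n$, formulas $\mu_n$ implied by $\mu$, definable sets $Y_n\supseteq Z$, and Morley sequences $(y^i_n\mid i<\omega)$. Let $\beta_0$ be equality and let $Y_0$ be the whole sort.

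Suppose $\beta_n$ and $Y_n$ are given. If $\mu(y,z,x)$, $\mu(y,z',x')$ and $\beta_n(x,x')$ hold, then $z,z'$ name equivalent elements. So there is a tight $\beta_{n+1}$ such that, for every sufficiently strong $\mu_n$,
\begin{equation}\label{cancel}
\mu_n(y,z,x)\wedge\mu_n(y,z',x')\wedge\beta_n(x,x')\vdash\beta_{n+1}(z,z').
\end{equation}
We also require that $\mu_n(y,z,x)$ implies $x\in Y_n$. Put
$$\chi_n(y,y',z,z')=\exists xx'\,[\mu_n(y,z,x)\wedge\mu_n(y',z',x')\wedge\beta_n(x,x')].$$
Let $\Delta_n(y,y',h)$ say that there are $z,z'$ naming some $k,k'$ with $h=kk'^{-1}$ and $\chi_n(y,y',z,z')$. With $\mu$ in place of $\mu_n$, this relation satisfies 2). As $\simeq$ is open, we can choose $\mu_n$ so that $\Delta_n$ itself satisfies 2).

Choose a definable $Y_n'\supseteq Z$ such that $\exists x\,\mu_n(y,z,x)$ holds for all $y,z\in Y_n'$. By assumption, 1) fails for $Y'_n$ and $\Delta_n$. So there is a Morley sequence $(y^i_n)$ in $Y_n'$ such that $\chi_n(y^0_n,y^1_n,z,z')$ has no solution in $Z\times Z$. By compactness it has no solution in $Y_{n+1}\times Y_{n+1}$, for some definable $Y_{n+1}$ with $Z\subseteq Y_{n+1}\subseteq Y'_n$. Only the type of the sequence matters, so we may take it indiscernible over $y^0_0,\dots,y^0_{n-1}$.

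Now let $\psi_n(x_0;y_0,\dots,y_n)$ be the formula
$$\exists x_1\dots x_{n+1}\ \Big[x_{n+1}\in Y_{n+1}\wedge\bigwedge_{j\leq n}\mu_j(y_j,x_{j+1},x_j)\Big].$$
Each $\psi_n(x_0;y^0_0,\dots,y^0_n)$ is consistent: choose $x_{n+1},x_n,\dots,x_0$ in turn, using $Y_{j+1}\subseteq Y'_j$. Also $\psi_{n+1}\vdash\psi_n$.

Suppose $x_0$ satisfies $\psi_n(x_0;y^0_0,\dots,y^0_{n-1},y^i_n)$ for both $i=0$ and $i=1$, with witnesses $x_j$ and $x'_j$. By (\ref{cancel}) and induction, $\beta_j(x_j,x_j')$ holds for all $j\leq n$. Then $\chi_n(y^0_n,y^1_n,x_{n+1},x'_{n+1})$ holds, against the choice of $Y_{n+1}$. So each $\psi_n(x_0;y^0_0,\dots,y^0_n)$ divides over $y^0_0,\dots,y^0_{n-1}$. This contradicts supersimplicity.\qed

Let $\theta\in r$ be a formula. An \emph{edge} $u\xrightarrow{a}v$ is a triple with $a\in X$ and $\theta(u,a,v)$. Note that $u$ and $v$ need not lie in $X$. A \emph{cone} over $(a,b,a',b')\in X^4$ is a tuple $(u,u',v,w)$ with
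$$u\xrightarrow{a}v,\qquad u\xrightarrow{b}w,\qquad u'\xrightarrow{a'}v,\qquad u'\xrightarrow{b'}w.$$
The \emph{gain} of $(a,b,a',b')$ is $(a^{-1}b)^{-1}(a'^{-1}b')$.

A \emph{route} from $o$ consists of $u_0,h$ with $\Delta(o,u_0,h)$, together with a walk $u_0,\dots,u_m$ along edges with labels $a_1,\dots,a_m$, where $1\leq m\leq 3$. Its \emph{end} is $u_m$. Its \emph{value} is $ha_1^{\pm1}\cdots a_m^{\pm1}$, with exponent $-1$ for the edges traversed backwards.

We choose $\theta\in r$ and $\phi\in p$ so that the following hold.

\begin{itemize}
\item[(a)] $\phi$ defines a subset of $Y$, and $\theta(u,a,v)$ implies $\phi(u)$, $\phi(v)$ and $v\in acl(ua)$.
\item[(b)] Every quadruple in $X^4$ that has a cone has its gain in $\Omega$.
\item[(c)] Let $o\models\phi$. Two routes from $o$ with the same end have $\simeq$-equivalent values, and two routes from $o$ with the same value have interalgebraic ends.
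\end{itemize}

\noindent To see that this is possible, put $r$ and $p$ in place of $\theta$ and $\phi$. Then an edge means that $ua=v$ in $G$. So the gain in (b) is 1, and by Lemma \ref{chain}(2) a route from $o$ with value $k$ has its end $\simeq ok$. Thus (a)--(c) hold. Their conclusions are open conditions, so compactness applies.

By (c), the end and the value of a route from $o\models\phi$ are interbounded over $o$.

\begin{definition}\em
A \emph{frame} is a quadruple $s=(a,b,a',b')\in X^4$ with $a,b,a'$ independent and with gain in $\Lambda$. A cone $(u,u',v,w)$ over $s$ is \emph{generic} if there are a closed set $C\ind s$ and $g\in G$, generic over $Cs$, such that the two entries of each of the pairs
$$U=(u,g),\qquad V=(v,ga),\qquad W=(w,gb),\qquad U'=(u',gaa'^{-1})$$
are interbounded over $C$. A frame is \emph{good} if it has a generic cone. $\Gamma$ is the set of gains of good frames.
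\end{definition}

In this situation the second entries of $U,V,W,U'$ are independent generics over $C$. By (b), $\Gamma\subseteq\Omega$.

Also $\Gamma\neq\emptyset$. Indeed, the independence theorem gives independent $u,a,b\in X$ such that $(u,a,ua)$ and $(u,b,ub)$ realize $r$. Put $v=ua$ and $w=ub$, and take $u'\equiv_{vw}u$ independent from $u$ over $vw$. Then $(u,u',v,w)$ is a generic cone over $(a,b,u'^{-1}v,u'^{-1}w)$.

\begin{claim}\label{translate}
If $t\in\Gamma$, every independent pair $a_1,b_1\in X$ extends to a good frame $(a_1,b_1,a_1',b_1')$ of gain $t$.
\end{claim}

\proof Take a good frame of gain $t$, with notation as in the definition. By the independence theorem applied to $tp(C/a)$ and $tp(C/b)$, we may move $a_1b_1$ by an automorphism so that $a_1b_1\ind C$, $a_1\equiv_C a$ and $b_1\equiv_C b$. Now work over $C$.

By the independence theorem there is $U_1\ind a_1b_1$, and then there are $V_1,W_1$, with
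$$U_1a_1V_1\equiv UaV,\qquad U_1b_1W_1\equiv UbW.$$
The second entries of $U_1,V_1,W_1$ have the form $g_1,g_1a_1,g_1b_1$, so they are independent generics. By the independence theorem again there is $U_1'\ind U_1V_1W_1$, and then there are $a_1',b_1'$, with
$$U'_1a_1'V_1\equiv U'a'V,\qquad U'_1b'_1W_1\equiv U'b'W.$$
Let $g_1'$ be the second entry of $U_1'$. As $t\in dcl(\emptyset)$, we have $g_1'a_1'=g_1a_1$ and $g_1'b_1'=g_1b_1t$. Hence $(a_1,b_1,a_1',b_1')$ has gain $t$, and $g_1,a_1,b_1,a_1'$ are independent generics over $C$. So the first entries form a generic cone.\qed

\begin{claim}\label{clopen}
Inside any type-definable set of frames, both the good frames and the other frames form type-definable sets.
\end{claim}

\proof Let $n$ be given by Fact \ref{ss}(2) for $p$. Given a frame $s$, take $s_i\equiv s$ and $e_i\in X$ for $i\leq n$, with $s_0,e_0,\dots,s_n,e_n$ independent. These requirements are type-definable, because a frame is bounded over its first three entries. So it suffices to show that, for \emph{every} such choice, $s$ is good if and only if the following first-order condition holds:

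\medskip
\noindent$(*)$ there are $v^*$ and cones $(u_i,u'_i,v_i,w_i)$ over $s_i$ with $u_i\xrightarrow{e_i}v^*$ for all $i\leq n$.
\medskip

Suppose $s$ has a generic cone $(u,u',v,w)$. Then $u\ind s$ and $v\ind a$. The independence theorem gives $u_i\ind s_ie_i$ with $u_is_i\equiv us$ and $u_ie_i\equiv ua$. Choose $v^*_i$ with $u_ie_iv_i^*\equiv uav$. As $v_i^*\in acl(u_ie_i)$ and $v_i^*\ind e_i$, we get $v_i^*\ind s_ie_i$. All the $v_i^*$ have the same type. So the types $tp(v_i^*/s_ie_i)$ have a common realization $v^*$, by the independence theorem. This gives $(*)$.

Conversely, assume $(*)$. By Lemma \ref{chain}(1) and extension there are $o\models\phi$ and $h$ with $\Delta(o,v^*,h)$, such that $o$ is independent from $(s_ie_i\mid i\leq n)$. Let $C=bdd(o)$ and $g_i=he_i^{-1}$. By (c), the elements $u_i,v_i,w_i,u_i'$ are interbounded over $C$ with $g_i,\ g_ia_i,\ g_ib_i,\ g_ia_ia_i'^{-1}$, where $s_i=(a_i,b_i,a_i',b_i')$. It remains to find $i$ such that $g_i$ is generic over $Cs_i$.

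Take $x\in X$ independent from everything so far. Put $k=h^{-1}x$ and $y_i=k^{-1}e_i^{-1}$, so that $g_i=xy_i$. Since $k$ is generic over $C$ and all the $s_ie_i$, the $y_i$ are independent generics over $Cks_0\dots s_n$. Hence the tuples $y_is_i$ are independent over $C$. By the choice of $n$, we have $x\ind_C y_is_i$ for some $i$. For this $i$, the element $g_i$ is generic over $Cs_i$. So $s_i$ is good, and so is $s$.\qed

Fix a generic $c\in G$. Suppose $(a,b)$ and $(a',b')$ are independent pairs from $X$ with $a^{-1}b\simeq c\simeq a'^{-1}b'$. Then $(a,b,a',b')$ is a frame if and only if $ab\ind_c a'b'$.

\begin{claim}\label{invariant}
Whether such a frame is good depends only on $tp(ab/bdd(c))$ and $tp(a'b'/bdd(c))$.
\end{claim}

\proof Let $s$ be good, with notation as in the definition. Let $s_1=(a_1,b_1,a_1',b_1')$ be a frame giving the same two types. We have $CV\ind s$ and $W\in bdd(CVc)$, so $CVW\ind_c s$. By the independence theorem over $bdd(c)$ there is $C_1V_1W_1\ind_c s_1$, and then there are $U_1,U_1'$, with
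$$C_1V_1W_1a_1b_1U_1\equiv_c CVWabU,\qquad C_1V_1W_1a'_1b'_1U'_1\equiv_c CVWa'b'U'.$$
Then $C_1V_1\ind s_1$, so the second entry $k$ of $V_1$ is generic over $C_1s_1$. The second entries of $U_1,W_1,U_1'$ are $ka_1^{-1}$, $ka_1^{-1}b_1$ and $ka_1'^{-1}$. So $s_1$ has a generic cone.\qed

\noindent\textbf{Proof of Theorem \ref{main}:} For $t\in\Lambda$, let $P_t$ be the set of types over $bdd(c)$ of independent pairs $a,b\in X$ with $a^{-1}b=ct$. By Remark \ref{stab}, $P_t\neq\emptyset$. Let $B$ be the closure of $\Omega$, and put
$$P=\bigcup_{t\in B}P_t,\qquad P'=\bigcup_{t\in BB}P_t.$$
Both are compact spaces of types.

Every pair in $P\times P'$ comes from a frame. Let $R\subseteq P\times P'$ be the set of pairs coming from good frames. By Claims \ref{clopen} and \ref{invariant}, both $R$ and its complement are closed. So $R$ is a finite union of open rectangles, and there are only finitely many distinct sections $R_q=\{q'\mid (q,q')\in R\}$.

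Let $t\in B$ and $q\in P_t$. By Claim \ref{translate}, $R_q$ meets $P_{t'}$ exactly when $t'\in t\Gamma$. So there are only finitely many sets $t\Gamma$ with $t\in B$. But if $t\Gamma=t'\Gamma$, then all powers of $t^{-1}t'$ lie in $\Gamma\Gamma^{-1}\subseteq\Omega\Omega^{-1}$, whence $t=t'$. Therefore $B$ is finite. Since $\Lambda$ is connected, it is trivial.

Now each $z\in Z$ names a single element, and the relation of naming the same element is defined on $Z$ by a tight formula. By compactness this formula defines an equivalence relation on a definable superset of $Z$. The image of $Z$ in the quotient is a type-definable set of imaginaries in hyperdefinable bijection with $G$. The last assertion of the theorem follows from Fact \ref{wagner}.\qed

\section{Nets}
In this section we work over a closed set, and $X$ is the set of realizations of a complete type. Only simplicity is used. The example to keep in mind is a generic type of a group, with $E(x,y)=bdd(x^{-1}y)$.

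\begin{definition}\em
A \emph{net} on $X$ assigns a closed set $E(x,y)$ to each independent pair from $X$, compatibly with automorphisms, so that:

\noindent 1) $E(x,y)=E(y,x)\subseteq bdd(xy)$, $\ E(x,y)\ind x$, and $y\in bdd(xE(x,y))$;

\noindent 2) $E(x,z)\subseteq bdd(E(x,y)E(y,z))$ for independent $x,y,z$.
\end{definition}

\begin{proposition}\label{netgroup}
Let $E$ be a net on $X$. There are a closed set $C$ and $x_1,x_2,x_3\in X$, with $C,x_1,x_2,x_3$ independent, and a $C$-hyperdefinable group with generic elements $g_{12}$, $g_{23}$ and $g_{13}=g_{12}g_{23}$, such that $g_{ij}$ is interbounded with $E(x_i,x_j)$ over $C$.
\end{proposition}

\subsection{Germs}

\begin{remark}\label{tree}\em
Let $x_0,\dots,x_n\in X$. Suppose each $x_i$ with $i>0$ is independent from some $x_{j(i)}$ with $j(i)<i$, and let $E_i=E(x_{j(i)},x_i)$. Then $x_0,\dots,x_n$ are independent if and only if $x_0,E_1,\dots,E_n$ are. Indeed, $x_i$ and $E_i$ are interbounded over $x_{j(i)}$, and each is independent from it.
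\end{remark}

Call independent pairs $xy$ and $x'y'$ \emph{parallel} if $xy\equiv_{E(x,y)}x'y'$. This forces $E(x,y)=E(x',y')$, so it is an equivalence relation.

\begin{lemma}
Parallelism is type-definable.
\end{lemma}

\proof Fix the type $\rho(x,z,e)$ of an independent pair $x,z$ together with an enumeration $e$ of $E(x,z)$. Let $\Phi(xy,x'y')$ say that for some $z,e,e'$ the triple $x,y,z$ is independent, $\rho(x,z,e)$ and $\rho(y,z,e')$ hold, and $xy\equiv_{bdd(ee')}x'y'$. This is type-definable, and it implies parallelism because $E(x,y)\subseteq bdd(ee')$.

For any independent $x,y$, the independence theorem provides such $z,e,e'$. Put $F=bdd(ee')$ and $E=E(x,y)$. By Remark \ref{tree}, $x\ind F$, so $xy\ind_E F$. Suppose $x'y'$ is parallel to $xy$ and independent from it over $E$. Amalgamating $tp(F/Exy)$ with its conjugate over $Ex'y'$ shows that $\Phi(xy,x'y')$ holds. Any two parallel pairs have a third parallel pair independent from both over $E$. So parallelism is $\Phi\circ\Phi$.\qed

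The class $g=\germ xy$ of a pair is its \emph{germ}, and $g^{-1}=\germ yx$. Then $g\in dcl(E(x,y))$ and $bdd(g)=E(x,y)$. For independent germs $g_1,\dots,g_n$ put
$$g_1*\dots*g_n=\{\germ{x_0}{x_n}\mid x_0,\dots,x_n\mbox{ are independent, }\germ{x_{i-1}}{x_i}=g_i\mbox{ for all }i\}.$$
Whenever we write a product, the factors are understood to be independent.

By the independence theorem and Remark \ref{tree}, $g*h$ is non-empty. The relation $k\in g*h$ is type-definable. It implies that $g,h,k$ are pairwise independent and that each is bounded over the other two. It is equivalent to each of $g\in k*h^{-1}$, $\ h\in g^{-1}*k$ and $k^{-1}\in h^{-1}*g^{-1}$.

\begin{lemma}\label{assoc}
$g_1*\dots*g_n$ is the union, over $k\in g_i*g_{i+1}$, of the sets $g_1*\dots*g_{i-1}*k*g_{i+2}*\dots*g_n$. Hence products can be bracketed arbitrarily.
\end{lemma}

\proof For one inclusion, delete $x_i$. For the other, let $x,y,z$ witness $k\in g_i*g_{i+1}$. Take a sequence witnessing that $l$ belongs to the shorter product, and let $x',z'$ be its consecutive terms with germ $k$. Let $B=bdd(g_ig_{i+1})$, and let $B'$ be the bounded closure of $k$ and the remaining $g_j$.

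Then $B\ind_k B'$, $\ xz\ind_k B$, $\ x'z'\ind_k B'$ and $xz\equiv_{bdd(k)}x'z'$. By the independence theorem we can move the two sequences, over $B$ and $B'$ respectively, so that $xz=x'z'$ and $x\ind BB'$. This fixes $l\in B'$. By Remark \ref{tree} the combined sequence is independent, so it witnesses $l\in g_1*\dots*g_n$.\qed

Call a net \emph{rigid} if, for all independent $g,h$, any two elements of $g*h$ are interbounded. Given a net and a germ $\gamma$, put $C=bdd(\gamma)$, and let $\hat X$ be the set of pairs $\hat x=(x,x^\circ)$ with germ $\gamma$. This is a complete type over $C$. By Remark \ref{tree}, $\hat E(\hat x,\hat y)=bdd(CE(x,y))$ is a net on $\hat X$ over $C$.

\begin{lemma}\label{rigid}
The net $\hat E$ is rigid.
\end{lemma}

\proof We begin with an observation about $E$. Let $u_1,u_2,u_3\in X$ be independent, and let $F_0=bdd(E(u_1,u_2)E(u_2,u_3))$. Let $u_1'u_2'u_3'$ be a conjugate of $u_1u_2u_3$ over $F_0$, independent from it over $F_0$. Put $U_i=bdd(u_iu_i')$.

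For $\{i,j,k\}=\{1,2,3\}$ we have $u_j'\in bdd(U_iu_j)$. Also $u_j\ind U_iU_k$, because $U_iU_k\subseteq bdd(u_iu_i'u_k)$. So $U_j\ind_{U_i}U_k$. It follows that the three intersections $U_i\cap U_j$ are one set $f$, and that $Cb(U_j/U_iU_k)\subseteq f$. Hence $u_j'\in bdd(fu_j)$ for each $j$.

Now let $\hat x,\hat y,\hat z$ and $\hat x',\hat y',\hat z'$ be triples, each independent over $C$, with $\germ{\hat x}{\hat y}=\germ{\hat x'}{\hat y'}$ and $\germ{\hat y}{\hat z}=\germ{\hat y'}{\hat z'}$. The set $F=bdd(CE(x,y)E(y,z))$ contains both $\hat E(\hat x,\hat z)$ and $\hat E(\hat x',\hat z')$. So we may assume the triples are independent over $F$, and then $xx'\ind F$.

The observation applies to $(x,y,y^\circ)$ and to $(z,y,y^\circ)$, with their primed copies. It gives the same set $f$ in both cases. Thus $f\subseteq bdd(xx')$ and $z'\in bdd(fz)$. Therefore
$$\hat E(\hat x',\hat z')\subseteq bdd(Cxx'z)\cap F=bdd(\hat E(\hat x,\hat z)xx')\cap F=\hat E(\hat x,\hat z).$$
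The reverse inclusion follows by symmetry.\qed

\subsection{The core relation}
By Lemma \ref{rigid} we may assume that the net is rigid. Replacing each $x\in X$ by an enumeration of $bdd(x)$ preserves rigidity, so we also assume that the elements of $X$ are closed.

Write $k\sim k'$ if $k,k'\in g*h$ for some $g,h$. This relation is type-definable, reflexive, symmetric and preserved by inversion. Let $d$ be the distance in the graph it defines. A pair at finite distance is a \emph{near pair}. By rigidity, the two germs in a near pair are interbounded. We shall show that finite distances are uniformly bounded.

\begin{lemma}\label{transport}
1) Let $k,k'\in g*h$, $\ m\ind gh$ and $n\in h*m$. Then $g*n$ meets both $k*m$ and $k'*m$.

\noindent 2) If $w\in k*m$ and $w'\in k'*m'$, then $d(w,w')\leq d(k,k')+d(m,m')+1$. Hence a product of $j$ germs has diameter at most $j-1$.
\end{lemma}

\proof 1) As $h\in n*m^{-1}$, we have $k\in (g*n)*m^{-1}$. So $k\in w*m^{-1}$ for some $w\in g*n$, and then $w\in k*m$. The same holds for $k'$.

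2) Suppose $k,k'\in g*h$ and $w\in k*m$. Moving $gh$ over $bdd(k)$, we may assume $m\ind gh$. Then $w\in g*n$ for some $n\in h*m$. By 1), $w$ is $\sim$-related to an element of $k'*m$. By inversion, the same holds for the second factor. Repeating this, we reach $k'*m'$ from $w$ in $d(k,k')+d(m,m')$ steps, and one more step reaches $w'$.\qed

Fix a complete type $\sigma$ of germs. Write $k\sim_\sigma k'$ if $k,k'\in g*h$ for some $g$ and some $h\models\sigma$.

\begin{lemma}\label{three}
If $k\sim k'$, there are $k_1,k_1'$ with $k\sim_\sigma k_1\sim_\sigma k_1'\sim_\sigma k'$.
\end{lemma}

\proof Given a germ $h=\germ xy$ and two types of germs, the independence theorem yields $z\ind xy$ such that $\germ yz$ and $\germ xz$ have these types. So in a relation $n\in h*m$ with $h$ given, we can prescribe the types of both $m$ and $n$.

Let $k,k'\in g*h$. Choose $m\ind gh$ and $n\in h*m$ with $m^{-1}\models\sigma$ and $n\models\sigma$. By Lemma \ref{transport}(1) there are $w,w'\in g*n$ with $w\in k*m$ and $w'\in k'*m$.

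By the first paragraph and inversion, there is $n_0\models\sigma$, independent from $m$, such that $n_0*m^{-1}$ contains a realization of $\sigma$. The independence theorem gives $n_1\ind wm$ with $n_1\equiv_{bdd(w)}n$ and $n_1\equiv_m n_0$. So $w,w'\in g_1*n_1$ for some $g_1$, and there is $h_1\in n_1*m^{-1}$ realizing $\sigma$.

By Lemma \ref{transport}(1) there are $k_1,k_1'\in g_1*h_1$ with $k_1\in w*m^{-1}$ and $k_1'\in w'*m^{-1}$. Since $k\in w*m^{-1}$ and $k'\in w'*m^{-1}$, we are done.\qed

\begin{lemma}\label{constant}
Let $(k,k')$ and $(a,a')$ be near pairs with $k\ind a$. Suppose $l\in m*a$ and $l'\in m*a'$ for some $m$ and some $ll'\equiv kk'$. Then $d(c,c')\leq 4$ for all $c\in k*a^{-1}$ and $c'\in k'*a'^{-1}$.
\end{lemma}

\proof Moving $mll'$ over $bdd(a)$, we may assume that $k,l,a$ are independent. Choose a germ $n\ind k$, then $w\in k*n$, then $n'\in k'^{-1}*w$. By Lemma \ref{transport}(2), $(n,n')$ is a near pair, so $nn'\ind k$. By the independence theorem we may assume that $nn'\ind kl$ and $nn'kk'\equiv nn'll'$. So we have
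$$w\in(k*n)\cap(k'*n')\quad\mbox{and some}\quad v\in(l*n)\cap(l'*n').$$
As $n\in l^{-1}*v$, we get $w\in (k*l^{-1})*v$. So $w*v^{-1}$ meets $k*l^{-1}$, and likewise it meets $k'*l'^{-1}$. Hence $d(j,j')\leq 3$ for all $j\in k*l^{-1}$ and $j'\in k'*l'^{-1}$.

Finally, $a^{-1}\in l^{-1}*m$ and $a'^{-1}\in l'^{-1}*m$. So $c\in j*m$ and $c'\in j'*m$ for some such $j,j'$. Now apply Lemma \ref{transport}(2).\qed

Fix $n\geq1$ and independent realizations $h_0,h_0',\dots,h_{n-1},h'_{n-1}$ of $\sigma$. Put
$$A=h_0^{-1}*h_0'*\dots*h_{n-1}^{-1}*h'_{n-1}.$$
This set has diameter at most $2n-1$. The next lemma says that it absorbs the displacement along any $\sim_\sigma$-path of length $n$.

\begin{lemma}\label{row}
Let $k_0\sim_\sigma\dots\sim_\sigma k_n$ and $a'\in A$. Then there are $a\in A$, a germ $m$ and $ll'\equiv k_0k_n$ with $l\in m*a$ and $l'\in m*a'$.
\end{lemma}

\proof Let $e$ enumerate $bdd(k_0)$. For $j<n$, choose independent triples $x_jy_jz_j$ and $x_j'y_j'z_j'$ with
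$$\germ{x_j}{y_j}=\germ{x'_j}{y'_j},\quad \germ{y_j}{z_j}=\germ{y'_j}{z'_j}\models\sigma,\quad\germ{x_j}{z_j}=k_j,\quad\germ{x'_j}{z'_j}=k_{j+1}.$$
Let $f_j$ enumerate $E(x_j,y_j)$. Let $u_0,v_0,u_1,\dots,v_{n-1},u_n$ be an independent sequence witnessing $a'\in A$. Thus $\germ{v_j}{u_j}=h_j$ and $\germ{v_j}{u_{j+1}}=h_j'$.

We find $o\in X$, independent from this sequence, and $e_0,\dots,e_n,\tilde f_0,\dots,\tilde f_{n-1}$ such that for all $j<n$,
\begin{equation}\label{glue}
o\,v_ju_j\tilde f_je_j\equiv x_jy_jz_jf_je,\qquad o\,v_ju_{j+1}\tilde f_je_{j+1}\equiv x_j'y_j'z_j'f_je.
\end{equation}
Each of these $2n$ conditions concerns two consecutive terms of the sequence. Each can be satisfied alone, since $h_j,h_j'\models\sigma$. Successive conditions agree on their common part, because parallelism gives
$$x_jy_jf_j\equiv x_j'y_j'f_j\quad\mbox{and}\quad x_j'z_j'e\equiv x_{j+1}z_{j+1}e.$$
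So we can add the conditions one at a time. At each step we apply the independence theorem to $o\tilde f_j$ over the closed set $v_j$, or to $oe_{j+1}$ over the closed set $u_{j+1}$. The two sides are the initial segment already treated and the next term of the sequence.

Let $k_i^j$ be the image of $k_i$ under an automorphism taking $e$ to $e_j$. Then $\germ o{u_j}=k_j^j$. Put $m=k_0^0$, $l=k_0^n$ and $l'=k_n^n$. The triple $o,u_0,u_n$ shows that $l'\in m*a'$.

For $j<n$, choose $g\in k_0^j*h_j^{-1}$. As $\germ o{v_j}\in k_j^j*h_j^{-1}$, the germs $g$ and $\germ o{v_j}$ form a near pair. So $g\in dcl(\tilde f_j)$. By (\ref{glue}) we have $e_jh_j\equiv_{\tilde f_j}e_{j+1}h_j'$, and therefore $g\in k_0^{j+1}*h_j'^{-1}$. Thus $k_0^{j+1}\in k_0^j*h_j^{-1}*h_j'$. Since $m$ is independent from $h_0h_0'\dots h_{n-1}h'_{n-1}$, Lemma \ref{assoc} gives $l\in m*a$ for some $a\in A$.\qed

\begin{lemma}\label{bound}
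Every near pair is at distance at most $98$.
\end{lemma}

\proof Let $k_0\sim_\sigma\dots\sim_\sigma k_{qn}$, and choose the $h_j,h_j'$ independent from $k_0$. Start with any $a_q\in A$. For $i=q-1,\dots,0$, apply Lemma \ref{row} to the path from $k_{in}$ to $k_{(i+1)n}$ and to $a_{i+1}$, and call the resulting element $a_i\in A$.

Choose $c_i\in k_{in}*a_i^{-1}$. By Lemma \ref{constant}, $d(c_i,c_{i+1})\leq4$. As $k_0\in c_0*a_0$ and $k_{qn}\in c_q*a_q$, Lemma \ref{transport}(2) gives
$$d(k_0,k_{qn})\leq 4q+(2n-1)+1=4q+2n.$$
Take $q=12$ and $n=25$. By Lemma \ref{three}, two germs at distance at most $100$ are joined by a $\sim_\sigma$-path of length $300$. So they are at distance at most $98$. The lemma follows by induction on the distance.\qed

\noindent\textbf{Proof of Proposition \ref{netgroup}:} By Lemma \ref{bound}, nearness is a type-definable equivalence relation on germs. The class $[g]$ is interbounded with $g$. By Lemma \ref{transport}(2), setting $[g][h]=[k]$ for $k\in g*h$ gives a well-defined, type-definable product of independent classes. It is associative by Lemma \ref{assoc}. The other hypotheses of Fact \ref{chunk} are the properties of $*$ listed before that lemma. Let $C$ be the base of the rigid net, take an independent triple in that net, and let $g_{ij}$ be the classes of its germs.\qed

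\section{The group configuration in supersimple theories}
In this section $T$ is supersimple. The following notions are understood over a set $A$, over which we work.

\begin{definition}\em
1) A \emph{triangle} is a triple of pairwise independent imaginaries, each algebraic over the other two.

\noindent 2) A triangle $(a,b,c)$ is \emph{modular} if the following holds. Let $b_1c_1$ and $b_2c_2$ realize $tp(bc/bdd(a))$ and be independent over $a$, and put $D_{12}=bdd(b_1b_2)\cap bdd(c_1c_2)$. Then $b_2\in bdd(b_1D_{12})$ and $c_2\in bdd(c_1D_{12})$.

\noindent 3) A \emph{group configuration} is a tuple $(a,b,c,x,y,z)$ of imaginaries such that:
\begin{itemize}
\item $(a,b,c)$ is a triangle;
\item every triple other than $abc$, $axy$, $byz$, $cxz$ is independent;
\item $x,y$ are interalgebraic over $a$, and $a\in bdd(Cb(xy/bdd(a)))$; the same holds for $(b;y,z)$ and for $(c;x,z)$.
\end{itemize}
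\end{definition}

\noindent The condition on canonical bases is the usual normalization. It can always be arranged by replacing $a,b,c$ with imaginaries interbounded with these canonical bases (see [DKM, Fact 2.2]).

\begin{theorem}\label{config}
Let $(a,b,c,x,y,z)$ be a group configuration over $A$ in a supersimple theory. Then there are a model $M\supseteq A$, independent from the configuration over $A$, and an $M$-definable transitive right action of a group $G$ on a set $S$, with the following property. There are generic $a',b',c'\in G$ and $x',y',z'\in S$, interalgebraic over $M$ with $a,b,c,x,y,z$ respectively, such that $c'=a'b'$, $\ y'=x'a'$ and $z'=y'b'$.
\end{theorem}

We first find the group.

\begin{proposition}\label{triangle}
Let $(a,b,c)$ be a modular triangle. There are a model $M\ind abc$ and an $M$-definable group with generic elements $a'$, $b'$ and $c'=a'b'$, interalgebraic over $M$ with $a,b,c$ respectively.
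\end{proposition}

\proof Let $X$ be the set of realizations of $tp(bc/bdd(a))$. Let $u_i=b_ic_i\in X$, for $i=1,2,3$, be independent over $a$. Define $D_{ij}$ as above and put $F=bdd(D_{12}D_{23})$.

We have $b_i\ind c_1c_2c_3$ and $c_i\ind b_1b_2b_3$. As $F\subseteq bdd(b_1b_2b_3)\cap bdd(c_1c_2c_3)$, the triple $F,b_i,c_i$ is independent for each $i$. In particular $F\ind a$. Since $b_3\in bdd(b_1F)$, we have $b_1b_3\ind_F c_1c_2c_3$, so $D_{13}\subseteq F$. Hence $E(u_1,u_2)=bdd(aD_{12})$ is a net on $X$ over $bdd(a)$.

Let $C\supseteq bdd(a)$, the triple $u_1,u_2,u_3$, the group $H$ and the $g_{ij}\in H$ be given by Proposition \ref{netgroup}. We may assume $u_3=bc$. Put $P=c_1b_2$. Then $P\ind abc$. Also $P\ind F$, because $c_1$ and $c_2$ are interbounded over $F$.

Over $P$, the sets $D_{23}$ and $D_{13}$ are interbounded with $b$ and $c$ respectively, by modularity. The set $D_{12}$ is interbounded with $a$ over $P$, since both are interbounded with $b_1$.

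As $C\ind F$, we can move $C$, $H$ and the $g_{ij}$ over $F$ so that $C\ind FPabc$. Take a model $M_0$ with $CP\subseteq dcl(M_0)$ and $M_0\ind abc$. Over $M_0$, the elements $g_{12},g_{23},g_{13}$ are generic and interbounded with $a,b,c$. In particular $SU(H)<\infty$.

Take $\alpha\equiv_{M_0}g_{12}$ and $\beta\equiv_{M_0}g_{23}$ with $\alpha\beta\ind_{M_0}abc$. The elements $\alpha^{-1}g_{12}$ and $g_{23}\beta^{-1}$ lie in $H^0_{M_0}$, and so does their product $\alpha^{-1}g_{13}\beta^{-1}$. By Theorem \ref{main}, there is a hyperdefinable homomorphism with bounded kernel from $H^0_{M_0}$ onto a subgroup of bounded index of a definable group $G$.

Choose a model $M\supseteq M_0$, independent from $abc$, over which $\alpha$, $\beta$ and $G$ are defined; for this we may replace $G$ by a conjugate over $M_0$. The images of the three elements are as required.\qed

\noindent\textbf{Proof of Theorem \ref{config}:} We first check that $(a,b,c)$ is modular. Let $b_1c_1,b_2c_2$ be as in the definition, and let $B=bdd(ab_1b_2)$. We have $xy\ind_a bc$. So the independence theorem gives $\tilde x\tilde y\ind_a B$ and $z_1,z_2$ with $b_ic_i\tilde x\tilde yz_i\equiv_{bdd(a)}bcxyz$. Each of $\tilde x,\tilde y,z_1$ is independent from $B$.

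Let $e=Cb(z_1z_2/B)$. Since $z_2\in bdd(z_1b_1b_2)\cap bdd(z_1c_1c_2)$, Remark \ref{cb} gives $e\subseteq D_{12}$ and $z_2\in bdd(z_1e)$. So $z_2\in bdd(\tilde yb_1e)$. By Remark \ref{cb} again, $Cb(\tilde yz_2/bdd(b_2))\subseteq bdd(b_1e)$, and hence $b_2\in bdd(b_1D_{12})$. In the same way $c_2\in bdd(c_1D_{12})$.

Apply Proposition \ref{triangle}, choosing the model independent from the whole configuration, and work over it. We may then assume that $a,b$ and $c=ab$ are generic elements of a definable group $G$.

Take $b^*c^*o\equiv_{axy}bcz$, independent from $bcz$ over $axy$. Then $a,x,b,b^*$ are independent. The element $o$ is independent from the configuration, and also from $abb^*$. Put
$$g_1=(c^*)^{-1},\qquad g_2=g_1a=(b^*)^{-1},\qquad g_3=g_2b=g_1c.$$
From now on we work over $o$ as well. The $g_i$ are independent generics, $x\in bdd(g_1)$ and $y\in bdd(g_2)$. Also $z\in bdd(g_2g_3)\cap bdd(g_1g_3)=bdd(g_3)$.

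Let $\bar x$ enumerate $bdd(x)$, let $q=tp(g_1,\bar x)$, and put
$$Z=\{k\in G\mid\exists (g,\xi)\models q\ [\,g\ind k\mbox{ and }(kg,\xi)\models q\,]\}.$$
This set is type-definable and contains 1. By the independence theorem, independent $k,k'\in Z$ have a common witness $(g,\xi)\ind kk'$. Then $(kg,\xi)$ witnesses $k'k^{-1}\in Z$. In particular $Z=Z^{-1}$. By Fact \ref{subgroup}, $H=Z\cdot Z$ is a subgroup whose generic elements lie in $Z$.

\begin{claim}
$x$ is interbounded with the coset $Hg_1$.
\end{claim}

\proof Let $g'\equiv_{\bar x}g_1$ with $g'\ind_x g_1$. As $ay\ind_x g_1$, the independence theorem gives $a_0y_0$ with $a_0\ind g_1g'$ and
$$a_0y_0g_1\equiv_{\bar x}a_0y_0g'\equiv_{\bar x}ayg_1.$$
Put $h=g_1a_0$ and $h'=g'a_0$. Each of $h,h'$ is independent from $a_0$ and has $y_0$ in its bounded closure.

From $g_1\ind_{xa_0}g'$ we get $h\ind_{y_0a_0}h'$. Together with $h'\ind_{y_0}a_0$, this gives $h'\ind_h a_0$, and so $a_0\ind hh'$. Hence $g_1=ha_0^{-1}$ is independent from $h'h^{-1}=g'g_1^{-1}$. Thus $g'g_1^{-1}\in Z$. Passing through an independent third realization, we see that all realizations of $tp(g_1/\bar x)$ lie in $Hg_1$. So $Hg_1\in bdd(x)$.

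Conversely, let $k$ be generic in $H$. Then $k\in Z$, and after an automorphism we may assume that $(g_1,\bar x)$ is a witness. So $x\in bdd(g_1)\cap bdd(kg_1)$. Now $SU(kg_1/g_1)=SU(H)\geq SU(kg_1/Hg_1)$, so $kg_1\ind_{Hg_1}g_1$. Therefore $x\in bdd(Hg_1)$.\qed

By the claim, $y$ and $Hg_2$ are interbounded over $a$. Both lie in $bdd(g_2)$, and $g_2\ind a$, so they are interbounded. The same argument with $c$ applies to $z$ and $Hg_3$.

By Fact \ref{wagner}, $H$ has bounded index in a definable subgroup $H_1\leq G$. We may take $H_1$ to be defined over a model $M$ that contains the current base and is independent from $g_1g_2g_3$ over it. Let $S$ be the set of right cosets of $H_1$, and let $x',y',z'$ be $H_1g_1,H_1g_2,H_1g_3$.\qed

\section{1-based types and the trichotomy}
Recall that a type over $A$ is \emph{1-based} if every tuple $\bar a$ of its realizations is independent from every $B\supseteq A$ over $bdd(A\bar a)\cap bdd(B)$. This property passes to extensions, to restrictions over which the type does not fork, to concatenations, and to elements of the bounded closure [W2]. The commutativity argument below is a version of the one in [HP] and [W1].

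\begin{proposition}\label{abelian}
Let $T$ be supersimple, and let $(a,b,c)$ be a triangle over $A$ whose type is 1-based. Then, over some model $M\supseteq A$ with $M\ind_A a$, the element $a$ is interalgebraic with a generic element of an $M$-definable abelian group.
\end{proposition}

\proof In the notation of the definition of modularity, 1-basedness gives $b_1b_2\ind_{D_{12}}c_1c_2$. Since $b_2\in bdd(b_1c_1c_2)$, we get $b_2\in bdd(b_1D_{12})$, and similarly for $c_2$. So Proposition \ref{triangle} gives a model $M_0$ and a group $G$. We work over $M_0$. Any two independent generic elements are interdefinable over their quotient, which is independent from each. Hence all generic types of $G$ are 1-based.

Let $g,x,k$ be independent generics. Put $y=gxk$ and $e=bdd(x,y)\cap bdd(g,k)$. Then $(g,k)\ind_e (x,y)$. Let $(g',k')$ be a conjugate of $(g,k)$ over $bdd(x,y)$, independent from it over that set. Then $(g,k,g',k')\ind_e (x,y)$. As $x\ind e$, the element $x$ is generic over $g,k,g',k'$.

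Now $x$ conjugates $k'k^{-1}$ to $h=g'^{-1}g$. So the centralizer of $h$ has a generic coset, and hence has finite index. Moreover $h$ is generic, since $g\ind g'$.

By Remark \ref{stab}, every element of $G^0_{M_0}$ is a product of four realizations of $tp(h)$ or their inverses. So the conjugacy classes of these elements have bounded finite size. By Fact \ref{wagner} and compactness, the same holds in a definable subgroup $G_1$ of finite index. By B.~H.~Neumann's theorem [N], a group with boundedly finite conjugacy classes has finite derived subgroup. Thus $G_1/[G_1,G_1]$ is a definable abelian group. After adding independent parameters, we can translate the generic element attached to $a$ into $G_1$ and take its image.\qed

\begin{corollary}\label{nontrivial}
Let $T$ be supersimple. Suppose the imaginaries $a,b,c$ are pairwise independent but not independent over $A$, and $tp(abc/A)$ is 1-based. Then $T$ interprets an infinite abelian group.
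\end{corollary}

\proof Work over $A$. Let $a_1=bdd(a)\cap bdd(bc)$, and define $b_1,c_1$ symmetrically. From $a\ind_{a_1}bc$ we get that $a_1$ is unbounded and that $c_1\subseteq bdd(a_1b)$. Then $b\ind_{b_1}ac$ gives $c_1\subseteq bdd(a_1b_1)$. By symmetry and Fact \ref{ss}(1), the sets $a_1,b_1,c_1$ are interbounded with the elements of a triangle. Now apply Proposition \ref{abelian}.\qed

A type of $SU$-rank 1 is \emph{trivial} if every pairwise independent set of its realizations is independent.

\begin{theorem}\label{trichotomy}
Let $T$ be any simple theory, and let $p\in S(\emptyset)$ have $D$-rank 1. Then one of the following holds.

\noindent 1) $p$ is trivial.

\noindent 2) $p$ is 1-based, and over some set $B$ a realization of a non-forking extension of $p$ is interalgebraic with a generic element of a $B$-definable abelian group of $D$-rank 1.

\noindent 3) $p$ is not 1-based. There are a formula $\chi(x,\bar z)$, algebraic in $x$, and a formula $\theta(x)$ in a non-forking extension of $p$, such that each non-algebraic realization of $\theta$ satisfies $\chi(x,\bar c)$ for some independent tuple $\bar c$ from $p$.
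\end{theorem}

\proof If $p$ is not 1-based, then 3) is [S, Theorem 3.8]. So assume that $p$ is 1-based and non-trivial. Let $D\in p$ have $D$-rank 1. As in [S], let $D_*$ be the structure induced on $D$ by the $\emptyset$-definable sets. It is supersimple of $SU$-rank 1, and $p$ is 1-based in $D_*$ by [S, Lemma 3.12 and Remark 3.16].

Take a minimal dependent set of pairwise independent realizations of $p$. It has at least three elements, and any three of them form a triangle over the rest. Proposition \ref{abelian}, applied in $D_*$, gives a set $B$ and an abelian group of $SU$-rank 1 definable over $B$ in $D_*^{eq}$.

This group is also definable in $\CC^{eq}$. By the Lascar equality, the ranks of its elements are computed from algebraic closure on $D$, so they are the same in both structures. Finally, a definable set of $SU$-rank 1 has $D$-rank 1.\qed

We end with an application to the theories studied in [S].

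\begin{corollary}
A countable hypersimple unidimensional theory that is s-essentially 1-based is $\aleph_1$-categorical or interprets an infinite abelian group.
\end{corollary}

\proof Such a theory is supersimple by [S1] and 1-based by [S, Section 3]. If it is trivial, it is $\aleph_1$-categorical by [S, Section 4]. Otherwise Corollary \ref{nontrivial} applies.\qed

\end{document}
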